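\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\per}{\operatorname{\mathsf{per}}}
\newcommand{\Stab}{\operatorname{\mathsf{Stab}}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ct}{\mathcal{T}}

\begin{document}

\title[Stability manifolds]{Stability manifolds of graded gentle algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A=kQ/I$ be a connected finite-dimensional graded gentle algebra of finite global dimension. We prove that the space of stability conditions on its perfect derived category is contractible if and only if $2|Q_1|<3|Q_0|$. For every $m\geq1$ we give an ungraded gentle algebra for which this space is homotopy equivalent to an infinite wedge of $m$-spheres. Thus components of stability manifolds of finite-dimensional algebras need be neither simply connected nor aspherical.\\
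{\bf Keywords}: derived category, stability condition, graded gentle algebra, quadratic differential, Stein manifold.\\
{\bf 2020 MSC}: 16E35, 18G80, 14F08, 32G15.
\end{abstract}

\section{Introduction}

The stability conditions on a triangulated category form a complex manifold \cite{Bridgeland}. A folklore conjecture predicts that this manifold, or at least each of its connected components, is contractible; see the introduction of \cite{QW}. Much of the evidence from representation theory comes from discrete categories. Contractibility holds for Dynkin quivers and for derived-discrete algebras of finite global dimension \cite{QW,BPP}, and more generally for silting-discrete algebras \cite{PSZ,AMY}.

Apart from the Dynkin case, derived-discrete algebras are gentle with one cycle. Kalck and Yang \cite{KY} showed that a graded gentle one-cycle algebra of finite global dimension is derived equivalent to a graded quiver of type $\tilde A$. The derived-discrete non-positively graded algebras have since been classified by Fushimi and Xing \cite{FX}. For any number of cycles, the perfect derived category is a partially wrapped Fukaya category of a surface \cite{HKK,LP}, and by the work of Haiden--Katzarkov--Kontsevich \cite{HKK} and Takeda \cite{Takeda} its stability conditions are flat structures on that surface. The resulting space is computed in \cite{HKK} for types $A$ and $\tilde A$, where the surface is a disc or an annulus. This leaves the following question.

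\begin{question*}
For which graded gentle algebras is the stability manifold contractible, and what can its topology be otherwise?
\end{question*}

We answer the first part for all algebras of finite global dimension. Write $\Stab(A)$ for the stability manifold of $\per(A)$, where $A$ is regarded as a dg algebra with zero differential. Let $g$ be the genus of the surface of $A$, $b$ the number of its boundary components and $N$ the number of its marked points (Section~\ref{s:gentle}).

\begin{theorem}\label{t:main}
Let $A=kQ/I$ be a connected finite-dimensional graded gentle algebra of finite global dimension.
\begin{itemize}
\item[(a)] If $2|Q_1|<3|Q_0|$, then $\Stab(A)$ is homeomorphic to $\C^{|Q_0|}$.
\item[(b)] If $2|Q_1|\geq3|Q_0|$, then $\Stab(A)$ is not contractible. More precisely, it is empty or its reduced rational homology is non-zero.
\item[(c)] If $N-b>g$, then $\Stab(A)$ is $(2(N-b-g)-1)$-connected.
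\end{itemize}
\end{theorem}

So contractibility depends neither on the relations nor on the grading. The inequality in (b) is equivalent to $N-b\leq2g-2$. Hence for $g<N-b\leq 2g-2$ the stability manifold is simply connected but not contractible.

In genus one the homotopy type can be made explicit. For $b\geq1$ let $A_b$ be the ungraded algebra with vertices $x_i,y_i$ ($i\in\Z/b$), arrows
\[
\alpha_i:x_i\to y_i,\qquad \beta_i:y_i\to x_i,\qquad \gamma_i:x_i\to y_{i+1},
\]
and relations $\alpha_i\beta_i=0=\beta_{i+1}\gamma_i$. Paths are composed from right to left. This is a gentle algebra of global dimension $3$. Put
\[
H_b=\{u\in\C^b\mid e^{u_1}+\ldots+e^{u_b}=1\},\qquad H_0=\emptyset.
\]

\begin{theorem}\label{t:torus}
\begin{itemize}
\item[(a)] The stability manifold of $\mathcal D^b(\mathsf{mod}\,A_b)$ is homeomorphic to $\C^{b+1}\times H_b$. For $b\geq2$ it is connected and homotopy equivalent to a wedge of countably infinitely many spheres of dimension $b-1$.
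\item[(b)] Let $A$ be as in Theorem~\ref{t:main}, with $g=1$ and $N=b$. Assume that its line field extends over the closed torus. Then $\Stab(A)$ is homeomorphic to $\C^{b+2}\times H_{b-1}$ if the extension is homotopic to a constant line field, and to $\C^{b+1}\times H_b$ otherwise.
\end{itemize}
\end{theorem}

For example, $A_2$ has four simple modules, and its stability manifold has a free fundamental group of infinite rank. That of $A_3$ is simply connected with $\pi_2\neq0$.

Two related phenomena should be credited. Disconnected stability manifolds have been noticed in connection with the genus one examples of Chang--Haiden--Schroll \cite{CHS}, and we claim no novelty for disconnectedness. For non-proper Fukaya categories, components with non-trivial fundamental group can be obtained by combining \cite{HKK} with results on strata of abelian differentials \cite{LM,Wajnryb}. We know of no earlier non-contractible component for a finite-dimensional algebra.

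Both theorems are derived from a description of $\Stab(A)$ by $g$ equations.

\begin{theorem}\label{t:model}
Let $A$ be as in Theorem~\ref{t:main}, and assume that its surface is not a disc. Let $Y$ be the contractible complex manifold of marked Riemann surfaces with polar parts defined in Section~\ref{ss:polar}. There is a holomorphic section $s$ of the dual Hodge bundle on $Y$, transverse to the zero section, such that $\Stab(A)$ is homeomorphic to $\C\times s^{-1}(0)$.
\end{theorem}

The equations are affine in the lower coefficients of the polar parts, and under the hypothesis of Theorem~\ref{t:main}(a) the Riemann--Roch theorem solves them. To prove (b), we divide by a maximal abelian group of Dehn twists. The quotient is a Stein manifold, so its homology vanishes above the middle dimension. We play this off against a torus of abelian differentials.

Here is the plan. Section~\ref{s:gentle} collects what we use about gentle algebras and flat surfaces. Theorem~\ref{t:model} is proved in Section~\ref{s:exp}. Section~\ref{s:twists} provides the Stein quotient and the torus. Theorem~\ref{t:torus} is proved in Section~\ref{s:genus-one} and Theorem~\ref{t:main} in Section~\ref{s:contract}.

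\section{Graded gentle algebras and flat surfaces}\label{s:gentle}

This section contains no new results. Throughout, $k$ is a field and $A=kQ/I$ is as in Theorem~\ref{t:main}; see \cite[Section 7.1]{KY} for the definition of a gentle algebra. Global dimension is taken after forgetting the grading. We put $n=|Q_0|$.

\subsection{The surface of an algebra}
By \cite{HKK,LP}, the category $\per(A)$ is the partially wrapped Fukaya category of a compact connected oriented surface $\Sigma$ with a line field $\eta$ and finitely many marked points on the boundary. (The marked intervals of \cite{HKK} are contracted to points here.) The $i$-th boundary component carries $N_i\geq1$ marked points, and $N=\sum_{i=1}^bN_i$.

The surface is a thickening of a ribbon graph. The edges of this graph are the vertices of $Q$. Its vertices are the permitted threads of $A$, and they correspond to the marked points. Therefore
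\[
N=2|Q_0|-|Q_1|,\qquad 2-2g-b=|Q_0|-|Q_1|.
\]
Putting $r=N-b$, we get
\begin{equation}\label{e:count}
n=N+2g-2+b,\qquad r-(2g-2)=3|Q_0|-2|Q_1|.
\end{equation}
The construction is local on $(Q,I)$. A covering of graded bound quivers therefore gives a covering of surfaces, with the pulled back line field.

\subsection{Stability conditions}
Stability conditions are required to have the support property with respect to $K_0(\per(A))\cong\Z^n$. Thus $\Stab(A)$ is a complex manifold of dimension $n$, possibly empty. The group $\C$ acts on it freely, and $\Stab(A)\to\Stab(A)/\C$ is a principal $\C$-bundle over a manifold. In particular this bundle is topologically trivial.

Let $C$ be a compact Riemann surface of genus $g$, with canonical bundle $K$ and distinct points $P=\{p_1,\ldots,p_b\}$. An \emph{exponential differential} is a nowhere vanishing holomorphic section $q$ of $K^2$ on $C\setminus P$ which, in a coordinate $\zeta$ centred at $p_i$, has the form
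\[
q=e^{f_i}\,\zeta^{k_i}\,(\text{unit})\,d\zeta^2 .
\]
Here $k_i\in\Z$ and $f_i$ has a pole of order exactly $N_i$. The integer $k_i$ and the \emph{polar part} of $f_i$, that is, its class modulo holomorphic germs, do not depend on $\zeta$.

There are $N_i$ \emph{decay directions} at $p_i$, along which the leading term of $f_i$ is real and negative. Each of them contributes one singular point, of infinite angle, to the completion of $C\setminus P$ for the flat metric $|q|$.

A \emph{marking} is an isotopy class of orientation preserving diffeomorphisms $\varphi$ from $\Sigma$ to the real blow-up of $C$ along $P$, sending the marked points to the decay directions. A \emph{grading} is a homotopy class of paths from $\varphi_*\eta$ to the horizontal line field of $q$. If a grading exists, then $k_i$ is determined by the winding number of $\eta$ along the $i$-th boundary component, and $\sum k_i=4g-4$. From now on $k_i$ has this value.

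\begin{theorem}[{\cite[Sections 2, 5 and 6]{HKK}, \cite{Takeda}}]\label{t:HKK}
\begin{itemize}
\item[(a)] The points of $\Stab(A)$ correspond bijectively to the isomorphism classes of marked and graded exponential differentials. The group $\C$ acts by rescaling $q$ and changing the grading accordingly.
\item[(b)] Every $\C$-orbit contains a point whose flat surface is glued from $n$ horizontal strips and from half-planes, with one singular point on each boundary line. Let $z_j$ be the vector in the upper half-plane $\mathbb H$ joining the two singular points of the $j$-th strip. Varying $z\in\mathbb H^n$, with the gluing pattern fixed, gives a chart of $\Stab(A)$.
\end{itemize}
\end{theorem}

In \cite{HKK} the marked flat surfaces are identified with exponential differentials and are shown to form a union of components of $\Stab(A)$. Takeda proves that there are no other components when, as here, every boundary component has a stop.

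If $\Sigma$ is a disc, then $\Stab(A)\cong\C^n$ by \cite[Section 6]{HKK}, and Theorem~\ref{t:main} holds. We exclude this case from now on.

\section{The equations of the stability manifold}\label{s:exp}

In this section we determine which polar parts come from exponential differentials, and we prove Theorem~\ref{t:model}.

\subsection{Polar parts}\label{ss:polar}
Choose one marked point on each boundary component of $\Sigma$. Let $B$ be the space of quadruples $(C,P,v,\varphi)$ up to isomorphism. Here $v_i$ is a non-zero tangent vector at $p_i$, and $\varphi$ is an isotopy class of orientation preserving diffeomorphisms from $\Sigma$ to the real blow-up which send the $i$-th chosen point to the direction of $v_i$.

If $\Sigma$ is an annulus, then $B\cong\C$. Otherwise $B$ is the universal cover of a $(\C^*)^b$-bundle over the Teichm\"uller space $\ct$ of $(C,P)$. In both cases $B$ is a complex manifold homeomorphic to $\C^{3g-3+2b}$.

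Let $Y$ be the space of points of $B$ together with polar parts $f_i$ at the $p_i$, subject to the condition
\[
f_i=-\zeta^{-N_i}+(\text{lower order poles})\quad\text{whenever }\partial_\zeta=v_i\text{ at }p_i.
\]
Then $v_i$ points in a decay direction. Conversely, the leading term of $f_i$ and a decay direction determine $v_i$. So a marked exponential differential defines a point of $Y$.

Put $D=\sum(N_i-1)p_i$, a divisor of degree $r$. The projection $Y\to B$ is a holomorphic affine bundle of rank $r$, modelled on the spaces $H^0(C,\co(D)/\co)$.

We write $E$ for the Hodge bundle, whose fibre is $H^0(C,K)$. Its dual has fibre $H^1(C,\co)$, with the pairing $\langle a,\omega\rangle=\frac1{2\pi i}\int_Ca\wedge\omega$.

\subsection{The obstruction}
Let $y\in Y$. Choose a nowhere vanishing smooth section $q_0$ of $K^2$ on $C\setminus P$ with the following two properties. Its horizontal line field is homotopic to $\varphi_*\eta$. Near $p_i$ it equals $e^{f_i}\zeta^{k_i}d\zeta^2$ times a smooth nowhere vanishing function which is also defined at $p_i$.

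Then $\bar\partial q_0/q_0$ is a smooth $(0,1)$-form on $C$. Any other choice is $e^hq_0$ with $h$ smooth on $C$. Hence the class
\[
s(y)=[\bar\partial q_0/q_0]\in H^1(C,\co)
\]
is well defined. It depends on $\varphi$ and $\eta$ only through the homotopy class of $\varphi_*\eta$.

\begin{lemma}\label{l:s}
\begin{itemize}
\item[(a)] The section $s$ is holomorphic. For $f'\in H^0(C,\co(D)/\co)$ and $\omega\in H^0(C,K)$ we have
\[
\langle s(y+f')-s(y),\omega\rangle=-\sum_i\Res_{p_i}(f'\omega).
\]
\item[(b)] The marked and graded exponential differentials over $y$ form one $\C$-orbit if $s(y)=0$. There are none if $s(y)\neq0$.
\item[(c)] The section $s$ is transverse to the zero section.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Extend $K^2|_{C\setminus P}$ to a line bundle on $C$ by declaring $e^{f_i}\zeta^{k_i}d\zeta^2$ to be a local generator at $p_i$. This bundle has degree zero and depends holomorphically on $y$. Since $q_0$ is a smooth trivialization of it, $s(y)$ is a logarithm of its class in $\operatorname{Pic}^0(C)$, up to a fixed normalizing constant. This logarithm is continuous in $y$, hence holomorphic.

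Passing from $y$ to $y+f'$ multiplies $q_0$ by $e^{\rho f'}$, where $\rho$ is a cut-off function equal to $1$ near $P$. The formula follows from Stokes' theorem.

(b) A differential $q$ over $y$ together with a grading is the same as a smooth function $h$ on $C$ such that $q=e^hq_0$ is holomorphic. Indeed, the choice of the logarithm $h$ records the grading. The equation for $h$ is $\bar\partial h=-\bar\partial q_0/q_0$. It has a solution exactly when $s(y)=0$, and the solution is unique up to a constant.

(c) Let $s(y)=0$ and let $q$ be a differential over $y$. Pick $x\in C\setminus P$ and a coordinate $w$ centred at $x$ with $q=dw^2$. We use a Schiffer variation: cut out a small disc around $x$ and glue in a disc with coordinate $w+\varepsilon/w$. This defines a holomorphic curve $y_\varepsilon$ in $Y$.

On the gluing annulus, $d(w+\varepsilon/w)^2$ and $q$ differ by the factor $(1-\varepsilon/w^2)^2$. So $s(y_\varepsilon)$ is represented, up to sign, by the \v Cech cocycle $2\log(1-\varepsilon/w^2)$. If $\omega=\phi(w)\,dw$ near $x$, then the derivative of $s(y_\varepsilon)$ at $\varepsilon=0$ pairs with $\omega$ to $\pm2\phi'(0)$.

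Suppose that $\omega$ annihilates the image of the derivative of $s$. Letting $x$ vary, we find that $\phi$ is constant. Hence $\omega^2$ is a constant multiple of $q$. As $q$ has essential singularities, $\omega=0$.
\end{proof}

By Lemma~\ref{l:s}(c) and \eqref{e:count}, the zero set $X=s^{-1}(0)$ is a closed complex submanifold of $Y$, with
\begin{equation}\label{e:dim}
\dim X=\dim B+r-g=n-1.
\end{equation}

\subsection{Comparison of the topologies}

\begin{proof}[Proof of Theorem~\ref{t:model}]
By Theorem~\ref{t:HKK}(a) and Lemma~\ref{l:s}(b), taking polar parts defines a bijection $\Stab(A)/\C\to X$. Both sides are manifolds of the same dimension. By invariance of domain it suffices to prove continuity, and this may be checked in a chart as in Theorem~\ref{t:HKK}(b).

Let $(C_z,q_z)$ correspond to $z\in\mathbb H^n$, and let $z'$ tend to $z$. Define a homeomorphism $F:C_z\to C_{z'}$ as follows. On the $j$-th strip it is the real-linear map fixing $1$ and sending $z_j$ to $z_j'$. On the half-planes it is the identity. The map $F$ respects the markings, and it is bi-Lipschitz for the flat metrics with constant tending to $1$. In particular it is quasiconformal with dilatation tending to $1$.

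By \cite{AB}, the pointed surfaces $C_{z'}$ converge to $C_z$ in Teichm\"uller space, and $F$ tends uniformly to the identity in local holomorphic coordinates of the universal curve. (For the annulus, use normalized quasiconformal maps of the sphere.) Since $F$ also tends to the identity in flat coordinates, the flat coordinates converge. Hence $q_{z'}\to q_z$ locally uniformly away from $P$.

The coefficients of $f_i$ are Cauchy integrals of $d\log(q/d\zeta^2)$ over a fixed small circle, so they converge as well. By the maximum principle, so do the units in the local form of $q_{z'}$.

It remains to exclude a jump of the marking by a rotation at the boundary. Let $\ell>0$ be the least distance between distinct singular points in the completed universal cover of $(C_z\setminus P,|q_z|)$. These singular points correspond to the lifts of the decay directions.

Let $c$ be a radial segment ending at $p_i$ in a decay direction of $q_z$. By the convergence just proved, we can take $c$ so short that the segment $c'$ with the same coordinates in $C_{z'}$ has flat length less than $\ell/4$, for all $z'$ near $z$. The paths $c'$ and $F(c)$ start at points whose distance tends to zero. For $z'$ near $z$, the sum of this distance and of their two lengths is less than $2\ell/3$. On the other hand, the number corresponding to $\ell$ for $C_{z'}$ tends to $\ell$. So lifts of $c'$ and $F(c)$ with nearby initial points end at the same singular point. Thus the marking transported by $F$ is the one obtained by continuity.
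\end{proof}

\section{Dehn twists and abelian differentials}\label{s:twists}

In this section $g\geq1$. We prepare the proofs of parts (b) and (c) of Theorem~\ref{t:main}.

\subsection{A Stein quotient}
Call a pants decomposition of $\Sigma$ \emph{tree-like} if $g$ of its curves lie in pairwise disjoint one-holed tori bounded by other curves of the decomposition or by the boundary, and all its remaining curves are separating. Call it \emph{adapted} if moreover $\eta$ has winding number zero along the $g$ non-separating curves.

A line field on a one-holed torus extends over the closed torus. Its winding number is then a linear function of the homology class of a non-separating simple closed curve, so it vanishes on one such curve. Hence every tree-like decomposition can be made adapted by a diffeomorphism supported in the one-holed tori.

Given an adapted decomposition, let $G$ be the group generated by the Dehn twists along its curves and along the boundary components. It is free abelian of rank $3g-3+2b=\dim B$. It acts freely and properly discontinuously on $B$, $Y$ and $E$.

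\begin{lemma}\label{l:stein}
The section $s$ is $G$-equivariant. The manifolds $B/G$, $Y/G$ and $E/G$ are Stein.
\end{lemma}

\begin{proof}
The twist along a curve $c$ changes the winding number of a closed curve $c'$ by $\pm(c\cdot c')$ times the winding number of $c$ \cite{HJ}. For the generators of $G$ one of the two factors vanishes. So $G$ preserves the homotopy class of $\eta$, and $s$ is equivariant.

Let $d=3g-3+b$, and let $G_0\cong\Z^d$ be the quotient of $G$ by the boundary twists. The horocyclic coordinates of Maskit and Kra \cite{Maskit,Kra} embed $\ct$ as a domain in $\C^d$, in such a way that the generators of $G_0$ act as the translations by $2$ in the coordinate directions. This domain is pseudoconvex \cite{BE}. Thus $\ct/G_0$ is a locally pseudoconvex domain in $(\C^*)^d$, and it is Stein by \cite{DG}.

Now $B/G$ is a product of $\C^*$-bundles over $\ct/G_0$, and $Y/G$ and $E/G$ are affine bundles over $B/G$. So all three are Stein.
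\end{proof}

\subsection{Differentials with prescribed zeros}
Let $\Omega\subset E$ be the set of pairs consisting of a point of $B$ and a form $\omega\in H^0(C,K(-D))$. Let $\Omega^\times$ be the part where $\omega\neq0$. By Lemma~\ref{l:s}(a), a form $\omega$ lies in $\Omega$ exactly when the function $\langle s(\cdot),\omega\rangle$ is constant on the corresponding fibre of $Y\to B$.

\begin{lemma}\label{l:smooth}
If $\Omega^\times$ is not empty, it is a complex manifold of dimension $m=\dim B+g-r$.
\end{lemma}

\begin{proof}
It is cut out of the complement of the zero section of $E$ by the $r$ coefficients of the jets of $\omega$ along $D$. At a point of $\Omega^\times$ write $\omega=\zeta^ad\zeta$ near $p_i$, with $a\geq N_i-1$.

Let $R$ be a small polynomial of degree less than $N_i-1$. On an annulus around $p_i$, the form $(\zeta^a+R(\zeta))d\zeta$ is the pull-back of $\zeta^ad\zeta$ under the map $\zeta\mapsto(\zeta^{a+1}+(a+1)\int_0^\zeta R)^{1/(a+1)}$, which is close to the identity. Regluing the disc by this map gives a holomorphic family of forms with jet $R$ at $p_i$. So the $r$ equations have independent differentials.
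\end{proof}

The next construction uses the operations of bubbling a handle and breaking up a zero from \cite{KZ}. What matters here is the number of independent twists they produce.

\begin{proposition}\label{p:torus}
Assume $g-1\leq r\leq2g-2$. There are an adapted pants decomposition, a compact torus $T$ of real dimension $m-1$, and a continuous map $T\to\Omega^\times/G$ such that the induced map $\pi_1(T)\to\pi_1(B/G)=G$ is injective.
\end{proposition}

\begin{proof}
We build inductively a family of pointed curves with holomorphic forms over a torus. At each stage the monodromy will be injective and will lie in the twist group of a tree-like pants decomposition.

\emph{The pieces.} Let $C_\lambda=\C^*/\lambda^\Z$, where $\lambda$ runs over a small circle around $0$. The monodromy of this family is the twist along $\{|z|=|\lambda|^{1/2}\}$. The function
\[
\theta(z)=\prod_{j\geq0}(1-\lambda^jz)(1-\lambda^{j+1}/z)
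\]
has simple zeros at $\lambda^\Z$ and satisfies $\theta(\lambda z)=-z^{-1}\theta(z)$. For an integer $a\geq0$ consider three kinds of pairs $(C',\omega')$. In each of them $\omega'$ has a single pole, of order $a+2$.
\begin{itemize}
\item[(i)] $C'=C_\lambda$ and $\omega'=\theta(z/y)^{a+2}\theta(z)^{-a-2}dz/z$, where $y=e^{2\pi i/(a+2)}$. We mark $y$, a zero of order $a+2$. The parameter is $\lambda$.
\item[(ii)] $C'=C_\lambda$ and $\omega'=\theta(z/y)^{a+1}\theta(zy^{a+1})\theta(z)^{-a-2}dz/z$, where $y$ runs over a small circle around $1$. We mark $y$, a zero of order $a+1$. The parameters are $\lambda$ and $y$.
\item[(iii)] $C'=\mathbb P^1$ and $\omega'=z^{a'}(z-1)^{a''}dz$, where $a',a''\geq0$ and $a'+a''=a$. We mark $0$ and $1$. There is no parameter.
\end{itemize}
In (i) and (ii), the circle $\{|z|=|\lambda|^{1/2}\}$ and a curve enclosing $1$ and $y$ form a pants decomposition of $C'\setminus\{1,y\}$. The monodromy of $\lambda$ is the twist along the first curve. In (ii), the monodromy of $y$ is the twist along the second.

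\emph{Gluing.} Suppose we have a family $(C,\omega)$ with a marked point $x$ at which $\omega$ has order $a$. Choose one of the pieces. The residue of $\omega'$ at its only pole is zero. So there are coordinates $u$ at $x$ and $u'$ at the pole with
\[
\omega=d(u^{a+1}),\qquad\omega'=d(u'^{\,-a-1}).
\]
After replacing the parameter tori by finite covers, they can be chosen continuously, on discs of uniform size.

Plumb $C$ and $C'$ by $uu'=t$, where $t$ runs over a small circle. The forms $\omega$ and $t^{a+1}\omega'$ agree on the neck. They give a holomorphic form on the new curve, on which $x$ is replaced by the marked points of $C'$.

The core of the neck is separating. Together with the curves on $C$ and $C'$ it forms a tree-like pants decomposition. The new monodromy lies in the twist group of this decomposition. Modulo the twist along the neck, it is the product of the monodromies of $C$ and $C'$, and the circle of $t$ maps to that twist. So the monodromy is again injective. The dimension of the torus has grown by $2$, $3$ or $1$ in cases (i), (ii) and (iii) respectively.

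\emph{The count.} Start from $(C_\lambda,dz/z)$ with the marked point $1$. Attach $r-g+1$ pieces of kind (i) and $2g-2-r$ pieces of kind (ii). The result has genus $g$ and a marked zero of order $r$. Now use $b-1$ pieces of kind (iii) to split this zero into marked points of orders $N_i-1$. The torus has dimension
\[
1+2(r-g+1)+3(2g-2-r)+(b-1)=4g-4+b-r.
\]
The coordinates $z$ provide tangent vectors at the marked points. Rotating them adds $b$ circles, whose monodromies are the boundary twists. The total dimension is $4g-4+2b-r=m-1$.

Finally, identify the real blow-up of one fibre with $\Sigma$ in such a way that the pants decomposition is adapted. The family then defines the required map.
\end{proof}

\section{Algebras of genus one}\label{s:genus-one}

In this section we write down the equation $s=0$ on a torus and deduce Theorem~\ref{t:torus}.

\begin{proof}[Proof of Theorem~\ref{t:torus}]
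We begin with (b). Here $N_i=1$ and $k_i=0$ for all $i$, and $Y=B$. Write $C=\C/(\Z+\tau\Z)$ and $z=\xi_1+\tau\xi_2$ with $\xi_1,\xi_2$ real. Writing $v_i=e^{u_i}\partial_z$ identifies $B$ with $\ct\times\C^b$, and then $f_i=-e^{u_i}/(z-p_i)$.

Up to homotopy, the extended line field is that of $e^{2\pi i(w_1\xi_1+w_2\xi_2)}dz^2$ for some $w_1,w_2\in\Z$. It is homotopic to a constant one exactly when $w_1=w_2=0$. With cut-off functions $\rho_i$ we may take
\[
q_0=\exp\Big(2\pi i(w_1\xi_1+w_2\xi_2)+\sum_i\rho_if_i\Big)\,dz^2.
\]
Stokes' theorem gives $\langle s,dz\rangle=w_1\tau-w_2+\sum_ie^{u_i}$. So $X$ is defined by
\[
e^{u_1}+\ldots+e^{u_b}=w_2-w_1\tau.
\]
If $(w_1,w_2)\neq(0,0)$, the right hand side has a holomorphic logarithm on $\ct$. Subtracting it from all $u_i$ gives $X\cong\ct\times H_b$. If $w_1=w_2=0$, dividing by $-e^{u_b}$ gives $X\cong\ct\times\C\times H_{b-1}$. Since $\ct$ is homeomorphic to $\C^b$, (b) follows from Theorem~\ref{t:model}.

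(a) The algebra $A_1$ has two vertices and three arrows. So $N=1$, which forces one boundary component and $g=1$. In particular $k_1=0$. The heart $\mathsf{mod}\,A_1$ supports stability conditions, so $\Stab(A_1)\neq\emptyset$. Since $H_0=\emptyset$, part (b) shows that $(w_1,w_2)\neq(0,0)$.

The bound quiver of $A_b$ is a cyclic covering of that of $A_1$, of degree $b$. A cyclic covering of a one-holed torus extends to an unramified covering of the closed torus, because the boundary is a commutator. So the surface of $A_b$ has genus one and $b$ boundary components, each with one marked point. Its line field extends over the closed torus. Its winding numbers are the restriction of a non-zero linear form to a sublattice of finite index, so they do not all vanish. By (b), $\Stab(A_b)\cong\C^{b+1}\times H_b$.

For $b\geq2$, the space $H_b/\Z^b=\{a\in(\C^*)^b\mid\sum a_i=1\}$ is the complement of $b$ hyperplanes in general position in $\C^{b-1}$, and $H_b$ is its universal abelian cover. By Hattori's theorem \cite{Hattori}, this complement is homotopy equivalent to the $(b-1)$-skeleton of the torus $(S^1)^b$. Hence $H_b$ is homotopy equivalent to the $(b-1)$-skeleton of the cubical subdivision of $\mathbb R^b$. This is a wedge of spheres of dimension $b-1$, one for each unit cube.
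\end{proof}

\section{Contractibility}\label{s:contract}

In this section we prove Theorem~\ref{t:main}. By Theorem~\ref{t:model} we may replace $\Stab(A)$ by $X$. By \eqref{e:count}, part (a) concerns the range $r\geq2g-1$ and part (b) the range $r\leq2g-2$.

\subsection{Solving the equations}
By Lemma~\ref{l:s}(a), the restriction of $s$ to a fibre of $Y\to B$ is an affine map. The cokernel of its linear part is dual to $H^0(C,K(-D))$.

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
If $r\geq2g-1$, then $K(-D)$ has negative degree, and the linear part is surjective at every point of $B$. So $X\to B$ is an affine bundle. Since $B$ is homeomorphic to a Euclidean space, so is $X$. Its dimension is given by \eqref{e:dim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(c)]
By (a) we may assume $g\geq1$. Let $W\subset B$ be the closed analytic subset where $H^0(C,K(-D))\neq0$, and let $W_j$ be the part where this space has dimension $j\geq1$. By Lemma~\ref{l:smooth}, $\dim W_j\leq m-j$. So $W$ has codimension at least $r-g+1$, and $B\setminus W$ is $2(r-g)$-connected.

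Over $B\setminus W$ the map $X\to B$ is an affine bundle. Over $W_j$ its non-empty fibres have dimension $r-g+j$. Hence the preimage of $W$ in $X$ has dimension at most $m+r-g=\dim B$. By \eqref{e:dim} its codimension is at least $r-g>0$. So the inclusion of its complement into $X$ is surjective on $\pi_i$ for $i\leq2(r-g)-1$. This proves (c).
\end{proof}

\subsection{The obstruction to contractibility}
We use the theorem of Andreotti and Frankel \cite{AF}: a Stein manifold of complex dimension $e$ has the homotopy type of a CW complex of dimension at most $e$. In particular, its homology with coefficients in any local system vanishes in degrees greater than $e$. Step 2 below is a form of the device known as dimensional reduction; compare \cite[Appendix A]{Davison}.

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
Let $r\leq2g-2$, so that $g\geq1$. Assume for a contradiction that $X$ is non-empty and rationally acyclic. Choose an adapted pants decomposition; if $r\geq g$, take the one in Proposition~\ref{p:torus}. A bar will denote the quotient by $G$. Since $X$ is acyclic and $B$ is contractible,
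\begin{equation}\label{e:group}
H_*(\bar X;L)\cong H_*(G;L)\cong H_*(\bar B;L)
\end{equation}
for every complex local system $L$ on $\bar B$. We denote the pull-backs of $L$ by the same letter.

\emph{Step 1: the case $r<g$.} By Lemma~\ref{l:stein}, $\bar X$ is a closed submanifold of the Stein manifold $\bar Y$. By \eqref{e:dim} its dimension is less than $\dim B$, which is the rank of $G$. So $H_{\dim B}(\bar X;\C)=0$, whereas $H_{\dim B}(G;\C)=\C$. This contradicts \eqref{e:group}.

From now on $g\leq r\leq2g-2$.

\emph{Step 2: $H_m(\bar\Omega^\times;L)=0$ for every non-trivial local system $L$ of rank one on $\bar B$.} Since $G$ is free abelian, $H_*(G;L)=0$. In this step $H_c^*$ denotes cohomology with compact supports and coefficients in $L$. Recall that a complex affine bundle of rank $e$ shifts $H_c^*$ by $2e$.

By \eqref{e:group} and Poincar\'e duality, $H_c^*$ vanishes for $\bar X$ and $\bar B$. So it vanishes for $\bar Y$ and $\bar E$, and therefore for $\bar Y\setminus\bar X$. Put
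\[
U=\{(y,\omega)\in\bar Y\times_{\bar B}\bar E\mid\langle s(y),\omega\rangle=1\}.
\]
This is an affine bundle over $\bar Y\setminus\bar X$. Hence $H_c^*(U)=0$.

Now project $U$ to $\bar E$. For $\omega\notin\bar\Omega$, the function $\langle s(\cdot),\omega\rangle$ is affine and non-constant on the fibre of $\bar Y$. So over $\bar E\setminus\bar\Omega$ the space $U$ is an affine bundle of rank $r-1$.

For $\omega\in\bar\Omega$ this function is a constant $c(\omega)$. The function $c$ is holomorphic on $\bar\Omega$ and homogeneous of degree one. Put $\Omega_1=c^{-1}(1)$. The part of $U$ over $\bar\Omega$ is an affine bundle of rank $r$ over $\Omega_1$.

The long exact sequence of this decomposition of $U$ gives the first of the following isomorphisms, for all $j$:
\[
H_c^j(\Omega_1)\cong H_c^{j+3}(\bar E\setminus\bar\Omega)\cong H_c^{j+2}(\bar\Omega)\cong H_c^{j+2}(\bar\Omega^\times).
\]
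The second holds because $H_c^*(\bar E)=0$. The third holds because $H_c^*$ vanishes for the zero section $\bar B$.

By homogeneity, $1$ is a regular value of $c$ on the manifold $\bar\Omega^\times$. So $\Omega_1$ is empty or a manifold of dimension $m-1$. It is closed in $\bar E$, hence Stein. Applying Poincar\'e duality twice, we obtain
\[
H_m(\bar\Omega^\times;L)\cong H_c^m(\bar\Omega^\times)\cong H_c^{m-2}(\Omega_1)\cong H_m(\Omega_1;L)=0.
\]

\emph{Step 3: a non-zero period.} Let $T\to\bar\Omega^\times$ be the torus of Proposition~\ref{p:torus}. Since $r\geq g$, its dimension $m-1$ is less than the rank of $G$.

As $\bar B$ is Stein, every class in $H^1(\bar B;\Z)=\operatorname{Hom}(G,\Z)$ is represented by a nowhere vanishing holomorphic function. Choose such functions $\psi_0,\psi_1,\ldots,\psi_{m-1}$ with the following properties. The classes of $\psi_1,\ldots,\psi_{m-1}$ restrict to a basis of $H^1(T;\mathbb Q)$. The class of $\psi_0$ is non-zero and restricts to zero on $T$. Then
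\[
\kappa=\frac{d\psi_1}{\psi_1}\wedge\ldots\wedge\frac{d\psi_{m-1}}{\psi_{m-1}}\quad\text{satisfies}\quad\int_T\kappa\neq0.
\]

Rescaling $\omega$ makes $\bar\Omega^\times$ a principal $\C^*$-bundle over a manifold of dimension $m-1$. On this base $\kappa$ is a holomorphic form of top degree. If $t$ is a local fibre coordinate, it follows that $\Theta=\kappa\wedge dt/t$ does not depend on the choice of $t$. So $\Theta$ is a holomorphic form of top degree on $\bar\Omega^\times$.

For $\sigma\in\C$, the multivalued form $\psi_0^\sigma\Theta$ is therefore closed. It can be integrated over cycles with coefficients in the local system $L_\sigma$ of branches of $\psi_0^\sigma$, and it vanishes on boundaries.

The function $\psi_0$ has a logarithm on $T$. Hence the map $T\times S^1\to\bar\Omega^\times$, in which $S^1$ rescales $\omega$, is an $m$-cycle with coefficients in $L_\sigma$. The period over it is
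\[
\int_{T\times S^1}\psi_0^\sigma\,\Theta=2\pi i\int_Te^{\sigma\log\psi_0}\,\kappa .
\]
This is continuous in $\sigma$ and non-zero at $\sigma=0$. For small $\sigma\neq0$ we conclude that $H_m(\bar\Omega^\times;L_\sigma)\neq0$. But $L_\sigma$ is then non-trivial, which contradicts Step 2.
\end{proof}

Our arguments do not treat algebras of infinite global dimension. In the range of Theorem~\ref{t:main}(b) they determine the homotopy type only in the cases of Theorem~\ref{t:torus}. Those cases suggest the following question.

\begin{question*}
Let $A$ be as in Theorem~\ref{t:main}. Is every component of $\Stab(A)$ homotopy equivalent to a wedge of spheres?
\end{question*}

\end{document}
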